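\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newcommand{\HH}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\title{Quasi-isometric rigidity of right-angled\\ hyperbolic buildings in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta$ and $\Delta'$ be locally finite, regular, thick hyperbolic buildings of dimension at least three whose chambers are compact right-angled polytopes. We prove that every quasi-isometry from $\Delta$ to $\Delta'$ lies at bounded distance from an isometry. The two-dimensional case is due to Bourdon and Pajot and to Xie. It follows that the associated graph products of finite cyclic groups are quasi-isometric only when they are isomorphic, and that every finitely generated group quasi-isometric to one of them is commensurable with it.
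\end{abstract}

\noindent
A space is \emph{quasi-isometrically rigid} if each of its quasi-isometries stays close to an isometry. Frigerio~\cite{Fri} proved this for the universal covering of a compact hyperbolic $n$-manifold with non-empty geodesic boundary, $n\geqslant3$, and deduced that two such manifolds with quasi-isometric fundamental groups are commensurable. His theorem is one half of the recent picture for Kleinian groups in~\cite{HL}. Lafont~\cite{Laf} obtained rigidity for spaces in which three or more such manifolds are glued along each boundary component. In both settings the distinguished hypersurfaces are disjoint, and the proof starts by recognizing them from the topology of the boundary at infinity.

If the branching hypersurfaces are allowed to cross, one is led to hyperbolic buildings, and that first step is lost: the boundary of a thick right-angled hyperbolic building is a Menger compactum~\cite{DO}. In dimension two, rigidity was proved by Bourdon and Pajot~\cite{BP} and by Xie~\cite{Xie}, by means of a Loewner metric on the boundary. No such metric is known in higher dimensions, and as far as we know rigidity had not been established for any thick hyperbolic building of dimension at least three. The closest result is due to Clais~\cite{Cla}, who proved the combinatorial Loewner property for buildings of constant thickness modelled on the dodecahedron and on the $120$-cell.

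We prove rigidity for all compact right-angled polytopes of dimension at least three and all choices of thickness. The proof needs no preferred metric on the boundary. It shows that a certain Sobolev norm, which a quasi-isometry may a priori distort by an arbitrary constant, is comparable to a quantity that quasi-isometries preserve exactly. Chambers which are not right-angled are not treated.

\section{Preliminaries and statements}

\paragraph{The buildings}
Let $P\subset\HH^n$, $n\geqslant3$, be a compact polytope with right dihedral angles. Such polytopes exist only for $n=3,4$, and there are infinitely many in both dimensions. Let $S$ be the set of facets of $P$ and $W$ the group generated by the reflections in them. Choose integers $q_s\geqslant2$, $s\in S$, and set
\[
\Gamma=\Gamma(P,q)=\langle\, S\mid s^{q_s+1}=1,\ ss'=s's\text{ if the facets }s,s'\text{ meet}\,\rangle .
\]
Take a copy of $P$, called a \emph{chamber}, for each $\gamma\in\Gamma$, and glue the chambers $\gamma,\gamma s,\dots,\gamma s^{q_s}$ along the facet $s$. These $q_s+1$ chambers form a \emph{panel}. The resulting space $\Delta=\Delta(P,q)$ is CAT$(-1)$, and $\Gamma$ acts on it properly and cocompactly. It is the unique building of type $W$ with these panel sizes~\cite{Dav,HP}.

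\paragraph{Rigidity}
Our main result is the following.

\begin{teo}\label{main}
Let $\Delta=\Delta(P,q)$ and $\Delta'=\Delta(P',q')$. For every $k$ there is $r$ such that every $k$-quasi-isometry $\Delta\to\Delta'$ lies within distance $r$ of a unique isometry.
\end{teo}

\paragraph{Classification and commensurability}
Two consequences are derived in Section~\ref{results}.

\begin{cor}\label{class}
The groups $\Gamma(P,q)$ and $\Gamma(P',q')$ are quasi-isometric if and only if some isometry $P\to P'$ carries $q$ to $q'$.
\end{cor}

\begin{cor}\label{comm}
Let $G$ be a finitely generated group quasi-isometric to $\Gamma(P,q)$. Then $G$ acts properly and cocompactly by isometries on $\Delta(P,q)$, and $G$ and $\Gamma(P,q)$ have isomorphic finite-index subgroups.
\end{cor}

In Section~\ref{counter} we note that neither the condition $q_s\geqslant2$ nor the shape of the chambers can simply be dropped.

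\paragraph{Method}
To a continuous function $u$ on $\partial\Delta$ we attach a number $\cP(u)$, which measures how much $u$ is forced to oscillate on the top-dimensional cycles of $\Delta$. It is exactly invariant under quasi-isometries. We regard $u$ as a random function on one apartment, and use a martingale inequality to show that $\cP(u)$ is comparable to the $\ell^p$-energy of $u$ when $p$ is just above a critical exponent. It follows that the quasi-isometry group is locally compact. It then preserves a quadratic form on $H^n_c(\Delta;\mathbb Z)$, whose shortest vectors are the chambers.

Several ingredients have known sources. The number $\cP(u)$ is a form of total persistence~\cite{CEHM}, and its role is modelled on that of the carpet modulus of Bonk and Merenkov~\cite{BM}. The equivalence relation in Proposition~\ref{open}, and the use of reflections to study its classes, come from Bourdon and Kleiner~\cite{BK1,BK2}. That proposition is a relative version of the submultiplicativity of combinatorial modulus~\cite{BK1,Car}. The quadratic form is the one carried by the Steinberg representation~\cite{Bor}; for the cohomology of buildings see~\cite{DDJMO}.

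\paragraph{Conventions}
We write $A\lesssim B$ if $A\leqslant CB$ with $C$ depending only on the building, and $A\asymp B$ if also $B\lesssim A$. These constants are uniform for exponents $p$ in a compact subset of $[1,\infty)$. We identify $\Delta$ with the graph whose vertices are the chambers, two being adjacent if they share a panel, and we put $Z=\partial\Delta$ and $\Sp=\partial\HH^n$. Standard facts on right-angled buildings can be found in~\cite{Cap}.

\section{Right-angled buildings}\label{buildings}

\paragraph{Walls and colours}
Fix a point $o$ in the interior of $P$. A \emph{wall} is a hyperplane of $\HH^n$ fixed by a reflection in $W$. Each wall $t$ has a type $s\in S$, and we put $q_t=q_s$. Two walls are either orthogonal or a positive distance apart, so at most $n$ walls meet pairwise. Let $C_t\subset\Sp$ be the open cap cut off by $t$ on the side away from $o$. Write $t'<t$ if $t'$ separates $o$ from $t$.

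For $w\in W$ let $N(w)$ be the set of walls separating $o$ from $wo$, and put
\[
|w|=\#N(w),\qquad q_w=\prod_{t\in N(w)}q_t .
\]
The set $N(w)$ is downward closed, and each of its downward closed subsets is of the form $N(w')$. Incomparable elements of $N(w)$ meet. The maximal elements are those bounding $wP$, and they have distinct types.

By the normal form in $\Gamma$, a chamber of $\Delta$ is a pair $x=(w,a)$, where $a$ gives each $t\in N(w)$ a \emph{colour} in $\{1,\dots,q_t\}$. Its length $|x|=|w|$ is its distance from the base chamber $c_0=(1,\emptyset)$. If $N(ws)=N(w)\cup\{t\}$, then $(w,a)$ and its $q_t$ extensions $(ws,a')$ form a panel.

Give $\Omega=\prod_t\{1,\dots,q_t\}$ the uniform product measure, with expectation $\E$. Each $\omega\in\Omega$ defines an apartment $\iota_\omega(w)=(w,\omega|_{N(w)})$. These maps extend to a continuous surjection $(W\cup\Sp)\times\Omega\to\Delta\cup Z$. For $\xi\in\Sp$, the point $\iota_\omega(\xi)$ depends only on the colours of the walls with $\xi\in C_t$, since these are the walls crossed by the ray from $o$ to $\xi$.

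\paragraph{Top-dimensional cohomology}
The group $H=H^n_c(\Delta;\mathbb Z)$ is generated by elements $v_x$, one for each chamber, with the relations that the sum over each panel vanishes. A class is \emph{supported} on a set of chambers if it is a combination of their classes.

A \emph{cycle} is a rational-valued function $z$ on the chambers, possibly of infinite support, whose sum over each panel vanishes. It \emph{detects} $\alpha\in H$ if $\langle\alpha,z\rangle\neq0$. We denote by $\partial z\subset Z$ the limit set of its support. If $z(w,a)\ne0$ and $|ws|>|w|$, then $z$ is non-zero on some extension $(ws,a')$. Hence:
\begin{equation}\label{lift}
\begin{array}{c}
\text{if $z(w,a)\neq0$, every gallery in $W$ from $w$ along which length}\\
\text{increases lifts to a gallery from $(w,a)$ in the support of $z$.}
\end{array}
\end{equation}

The buildings are contractible, so a quasi-isometry $F$ can be approximated by a cellular map, unique up to bounded homotopy~\cite{Ger}. Thus $F$ induces isomorphisms on $H$ and on cycles which preserve the pairing. The class $Fv_x$ is supported in a ball around $F(x)$ whose radius depends only on the constants of $F$. Likewise $\partial(Fz)=F(\partial z)$.

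\paragraph{A basis}
Fix a function $b\colon S\to\{1,2\}$, and regard it as a function of walls through their types. Call $x=(w,a)$ \emph{regular} if $a(t)\neq b(t)$ for each maximal $t\in N(w)$. Every chamber is regular for at least one of the $2^{\#S}$ choices of $b$.

For regular $x$ and $\omega\in\Omega$ define a function $z_{x,\omega}$ as follows. Let $I$ be a set of maximal elements of $N(w)$ and let $N(w')\supset N(w)$. Colour $N(w')$ by $b$ on $I$, by $a$ on $N(w)\setminus I$, and by $\omega$ elsewhere. Give the resulting chamber the value $(-1)^{\#I+|w'|-|w|}$, and give all other chambers the value $0$.

This is a cycle. Indeed, a panel meeting its support lies over a wall which is either outside $N(w)$ or maximal in $N(w)$, and in both cases the panel contains exactly two chambers of the support, with opposite signs. The cycle equals $1$ at $x$ and vanishes at all other regular chambers of length at most $|x|$. For random $\omega$, a given chamber $y$ lies in its support with probability at most $2^{|x|-|y|}$.

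\begin{lemma}\label{basis}
The classes of the regular chambers form a basis of $H$, and the expansion of $v_y$ involves only chambers of length at most $|y|$. If $x$ is a longest chamber in the expansion of $\alpha$, then every $z_{x,\omega}$ detects $\alpha$.
\end{lemma}
\begin{proof}
If a maximal wall $t$ of $y$ has colour $b(t)$, the panel relation expresses $v_y$ through one shorter chamber and chambers of the same length with fewer such walls. This proves spanning and the bound on lengths. Pairing with the cycles $z_{x,\omega}$ proves the rest.
\end{proof}

\begin{lemma}\label{far}
For all $R$ and $k$ there is $R'$ such that a non-zero class supported in a ball of radius $R$ cannot also be supported on $k$ chambers outside the concentric ball of radius $R'$.
\end{lemma}
\begin{proof}
Take the centre as base chamber and $x$ as in Lemma~\ref{basis}. If $k2^{R-R'}<1$, some $z_{x,\omega}$ vanishes on the $k$ chambers.
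\end{proof}

\paragraph{An invariant form}
In this paragraph $\Delta$ may be any regular right-angled building of finite rank with all $q_s\geqslant2$, and $H$ is defined by the same generators and relations. A class $\Sigma$ of parallel panels of type $s$ is called a \emph{branch}. The chambers of these panels form its \emph{carrier}, which is the product of a building of smaller rank with a panel $\{0,\dots,q_s\}$. The branch divides $\Delta$ into $q_s+1$ \emph{wings}, and it \emph{separates} chambers lying in different wings. Two branches either cross, or are disjoint and each lies in one wing of the other. A chamber outside the carrier of $\Sigma$ is separated from that carrier by a branch disjoint from $\Sigma$.

Let $(v_x,v_y)$ be the product of the numbers $-1/q_s$ over the branches separating $x$ from $y$, where $s$ is the type of the branch. This is compatible with the panel relations and defines a symmetric bilinear form on $H$. Write $\|\alpha\|^2=(\alpha,\alpha)$.

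\begin{lemma}\label{unique}
Every bilinear form on $H$ invariant under type-preserving automorphisms is a multiple of $(\cdot,\cdot)$.
\end{lemma}
\begin{proof}
These automorphisms are transitive on pairs of chambers at a given Weyl distance $w$. So the value of the form on such a pair is a function $\beta(w)$. The panel relations give $\beta(ws)=-\beta(w)/q_s$ whenever $|ws|>|w|$.
\end{proof}

\begin{prop}\label{short}
The form is positive semidefinite on $H\otimes\mathbb R$. Every non-zero $\alpha\in H$ has $\|\alpha\|\geqslant1$, with equality only if $\alpha=\pm v_x$ for some chamber $x$.
\end{prop}
\begin{proof}
We use induction on the rank and then on the size of the set $\cW$ of branches separating two chambers in the support of a representative of $\alpha$. For integral $\alpha$ we choose an integral representative with $\cW$ as small as possible. The case $\cW=\emptyset$ is clear.

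Suppose that the elements of $\cW$ cross pairwise, and let $\Sigma\in\cW$ have $q+1$ wings. The support lies in the carrier of $\Sigma$. So $\alpha=\sum_{i=0}^q\beta_i\otimes i$, where the $\beta_i$ are classes in a building of smaller rank, and
\[
\|\alpha\|^2=\frac1q\sum_{i<j}\|\beta_i-\beta_j\|^2\geqslant0 .
\]
If $\alpha$ is integral and non-zero, the $\beta_i$ are not all equal. Then at least $q$ of the differences are non-zero, and exactly $q$ only if all the $\beta_i$ but one agree. The assertions follow by induction.

Otherwise choose disjoint $\Sigma_1,\Sigma_2\in\cW$ separated by as many branches as possible. Number the $q+1$ wings of $\Sigma_1$ so that wing $0$ contains $\Sigma_2$. By maximality, the chambers of the support in the other wings lie in the carrier of $\Sigma_1$. Thus $\alpha=\alpha_0+\sum_{i=1}^q\beta_i\otimes i$, with $\alpha_0$ supported in wing $0$. Let $\bar\beta$ be the mean of $\beta_1,\dots,\beta_q$, and put $\alpha_1=\sum_{i=1}^q(\beta_i-\bar\beta)\otimes i$. Then $\alpha_1$ is orthogonal to every chamber of wing $0$, and
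\[
\|\alpha_1\|^2=\frac{q+1}{q^2}\sum_{1\leqslant i<j\leqslant q}\|\beta_i-\beta_j\|^2 .
\]
The class $\alpha-\alpha_1=\alpha_0-\bar\beta\otimes0$ is supported in wing $0$ and has a smaller set $\cW$. This proves semidefiniteness.

If $\alpha$ is integral, the classes $\beta_1,\dots,\beta_q$ are not all equal, since otherwise $\alpha_0-\beta_1\otimes 0$ would be a better representative. Hence $\|\alpha_1\|^2\geqslant(q+1)(q-1)/q^2\geqslant3/4$. The branch $\Sigma_2$ gives in the same way a class $\alpha_2$, which is supported in wing $0$ of $\Sigma_1$ and so is orthogonal to $\alpha_1$. As $(\alpha,\alpha_i)=\|\alpha_i\|^2$, Bessel's inequality gives $\|\alpha\|^2\geqslant3/2$.
\end{proof}

\section{Weighted functions on the sphere}\label{sphere}

\paragraph{Two energies}
Give $\Sp$ the round metric seen from $o$. For each integer $m\geqslant0$ let $\cB_m$ be a family of closed balls of radius $e^{-m}$ whose centres form a maximal $e^{-m}$-separated set. For $B\in\cB_m$ choose $w_B\in W$ such that $w_BP$ contains the point at distance $m$ from $o$ towards the centre of $B$. Put $q(B)=q_{w_B}$.

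A geodesic segment crosses exactly the walls separating its endpoints. Therefore, if $B'\in\cB_{m+j}$ meets the dilate $\lambda B$, then
\begin{equation}\label{weights}
q(B')\asymp q(B)\,q_{w_B^{-1}w_{B'}},\qquad e^{cj}\lesssim q(B')/q(B)\lesssim e^{Cj},
\end{equation}
where $c>0$ and the implied constants depend on $\lambda$. On $\lambda B$ the map $w_B^{-1}$ multiplies distances by $e^m$, up to a bounded factor.

For a function $f$ on $W$, respectively a continuous function $f$ on $\Sp$, set
\[
[f]_p^p=\sum_{w\in W}\sum_{s\in S}q_w|f(ws)-f(w)|^p,
\]
\[
e_m(f)=\sum_{B\in\cB_m}q(B)\osc(f,B)^p,\qquad |f|_p^p=\sum_m e_m(f).
\]

\begin{lemma}\label{hardy}
If $[f]_p<\infty$, then $f$ extends continuously to $\Sp$ and $|f|_p\lesssim[f]_p$. Every continuous function with $|f|_p<\infty$ arises in this way.
\end{lemma}
\begin{proof}
The function $g(w)=\max_s|f(ws)-f(w)|$ decays exponentially, so $f$ extends. For $B\in\cB_m$, follow galleries from $w_B$ along geodesic rays to the points of $B$. This gives $\osc(f,B)\lesssim\sum_{j\geqslant0}\max_{T_j(B)}g$, where $T_j(B)$ consists of the elements at bounded distance from some $w_{B'}$ with $B'\in\cB_{m+j}$ meeting $B$. By~\eqref{weights},
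\[
q(B)^{1/p}\osc(f,B)\lesssim\sum_j e^{-cj/p}\Big(\sum_{w\in T_j(B)}q_wg(w)^p\Big)^{1/p}.
\]
For fixed $j$ the sets $T_j(B)$ have bounded overlap, and Minkowski's inequality applies. For the converse, let $f(w)$ be the value of $f$ at the radial projection of $wo$.
\end{proof}

\paragraph{The critical exponent}
Let $Q$ be the infimum of the $p\geqslant1$ for which some non-constant $f$ has $|f|_p<\infty$. Lipschitz functions show that $Q$ is finite. If $f$ is non-constant, it changes by a definite amount along a family of parallel arcs, so $\sum_{B\in\cB_m}\osc(f,B)\geqslant c_fe^{m(n-2)}$ with $c_f>0$. H\"older's inequality then gives $e_m(f)\gtrsim c_f^pe^{m(n-1-p)}$. Hence $Q\geqslant n-1\geqslant2$.

\begin{prop}\label{open}
If $|f|_Q<\infty$, then $f$ is constant.
\end{prop}
\begin{proof}
In this proof $e_m$ refers to the exponent $Q$. Let $\cR$ be the space of continuous functions with $|f|_Q<\infty$. It is a $W$-invariant algebra, closed under maxima and minima. Declare two points of $\Sp$ equivalent if all functions in $\cR$ agree on them. This is a closed $W$-invariant relation. If no class meets both of two compact sets, then by compactness some $\psi\in\cR$ with $0\leqslant\psi\leqslant1$ equals $1$ on the first set and $0$ on the second.

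\smallskip\noindent\emph{Step 1: classes are connected.}
Suppose that a class is contained in, and meets both of, two open sets $U_1,U_2$ with disjoint closures. Take $\psi\in\cR$ equal to $1$ on the class and to $0$ outside $U_1\cup U_2$. The product of $\psi$ with the indicator function of $U_1$ lies in $\cR$ and is not constant on the class, a contradiction.

\smallskip\noindent\emph{Step 2: large classes are isolated.}
Let $d>0$. By compactness there are finitely many pairs of disjoint walls such that any two points at distance at least $d$ are separated by both walls of some pair. A class of diameter at least $d$ is connected, so it meets the boundary spheres of both walls of a pair. It is then invariant under the two reflections, and so contains the attracting fixed point of their product. Hence only finitely many classes have diameter at least $d$.

It follows that there is $\Lambda\geqslant60$ with this property: for $B\in\cB_m$, at most one class of diameter at least $\Lambda e^{-m}$ meets $10B$. Indeed, such a class meets both $10B$ and the complement of $(\Lambda/3)B$. Its image under $w_B^{-1}$ therefore has diameter bounded below independently of $\Lambda$, and meets a fixed set of diameter $\lesssim1/\Lambda$. For large $\Lambda$ two distinct classes cannot do this.

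\smallskip\noindent\emph{Step 3: replacing the fine structure of a function.}
Let $f\in\cR$ and let $m$ be large. Call $B\in\cB_m$ \emph{tied} to a class $Y$ if $\diam Y\geqslant\Lambda e^{-m}$ and $Y$ meets $2B$. Call $B$ \emph{free} if it is tied to no class. By Step 2, tied balls at distance at most $2e^{-m}$ are tied to the same class. Let $g$ be the function on the union of the tied balls which equals $f(Y)$ on those tied to $Y$.

If $B$ is free, every class meeting $2B$ lies in $(\Lambda+2)B$. So there is $\psi_B\in\cR$, with values in $[0,1]$, equal to $1$ on $B$ and to $0$ outside $(\Lambda+3)B$. We may take $\psi_B\circ w_B$ in a finite set $\Psi\subset\cR$ independent of $m$ and $B$. To see this, note that the pairs
\[
\big(w_B^{-1}B,\ w_B^{-1}(\Sp\setminus(\Lambda+3)B)\big)
\]
form a precompact family in the Hausdorff topology. Because of the margins in the radii, no class meets both members of a limiting pair. The same then holds for small neighbourhoods of the two members, so one function serves all nearby pairs.

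Order the free balls, let $\xi_B$ be the centre of $B$, and put
\[
f_m=\sum_{B\text{ free}}f(\xi_B)\,\psi_B\prod_{B'<B}(1-\psi_{B'})\;+\;g\prod_{B\text{ free}}(1-\psi_B).
\]
The last product vanishes on all free balls, so $f_m$ is well defined and continuous. Near any $B\in\cB_m$ it is a convex combination of values taken by $f$ on $(\Lambda+6)B$. Each weight involves boundedly many of the functions $\psi_{B'}$. The dilate $(\Lambda+6)B$ is covered by a bounded chain of balls of $\cB_m$, so
\begin{equation}\label{near}
\sum_{B\in\cB_m}q(B)\sup_B|f_m-f|^Q\lesssim e_m(f).
\end{equation}
On a ball of $\cB_{m+j}$ meeting $B$, with $j\geqslant1$, the oscillation of $f_m$ is at most a constant times $\osc(f,(\Lambda+6)B)$ times the sum of the oscillations of the nearby $\psi_{B'}$. By~\eqref{weights},
\begin{equation}\label{tail}
e_{m+j}(f_m)\lesssim\tau_j\,e_m(f),\qquad \tau_j=\max_{\psi\in\Psi}\sum_{|i-j|\leqslant C}e_i(\psi).
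\end{equation}
Since $\sum_j\tau_j<\infty$, we have $f_m\in\cR$.

\smallskip\noindent\emph{Step 4: iteration.}
Suppose that $f\in\cR$ is not constant. Fix $j$ so large that~\eqref{tail} gives the factor $1/2$. Put $m_i=m_0+ij$, $f^0=f$ and $f^{i+1}=(f^i)_{m_i}$. Then $e_{m_i}(f^i)\leqslant2^{-i}e_{m_0}(f)$. By~\eqref{near} the $f^i$ converge uniformly to a function $f^\infty$. It is non-constant if $m_0$ is large, because $e_{m_0}(f)\to0$. For $B\in\cB_{m_i}$ we have
\[
\osc(f^\infty,B)\leqslant\osc(f^i,B)+2\sum_{h\geqslant i}\sup_B|f^{h+1}-f^h| .
\]
By~\eqref{weights}, \eqref{near} and Minkowski's inequality, $e_{m_i}(f^\infty)\lesssim2^{-i}e_{m_0}(f)$. Thus $e_m(f^\infty)$ decays exponentially in $m$. The sum $\sum_{B\in\cB_m}q(B)$ grows at most exponentially, so H\"older's inequality gives $|f^\infty|_p<\infty$ for some $p<Q$. This contradicts the definition of $Q$.
\end{proof}

\begin{cor}\label{eta}
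Let $\eta(p)$ be the least constant such that $\osc(f,\Sp)^p\leqslant\eta(p)[f]_p^p$ for all $f$ with $[f]_p<\infty$. Then $\eta(p)\to0$ as $p$ decreases to $Q$.
\end{cor}
\begin{proof}
Otherwise Lemma~\ref{hardy} gives exponents $p_k\to Q$ and functions $f_k$ on $\Sp$ with minimum $0$, maximum $1$ and $|f_k|_{p_k}$ bounded. They are equicontinuous, since $\osc(f_k,B)\leqslant|f_k|_{p_k}q(B)^{-1/p_k}$. A subsequential limit is non-constant, and has $|f|_Q<\infty$ by Fatou's lemma.
\end{proof}

\paragraph{Two continua}
We will need one test function with connected extremal sets.

\begin{lemma}\label{two}
Let $p>Q$. There are continua $Y,Y'\subset\Sp$, neither contained in any cap $C_t$, and a continuous function $f$ with $|f|_p<\infty$ which equals $0$ on $Y$ and $1$ on $Y'$.
\end{lemma}
\begin{proof}
Take a non-constant $h$ with $|h|_p<\infty$, and closed balls $O,O'$ with $\max_Oh<\min_{O'}h$. Let $h^*(\xi)$ be the infimum, over paths from $O$ to $\xi$, of the maximum of $h$ along the path. Then $h^*\geqslant h$, and $\osc(h^*,B)\leqslant\osc(h,B)$ for every ball $B$. So $h^*$ is continuous and $|h^*|_p<\infty$.

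For $\max_Oh<r<r'<\min_{O'}h$ let $U=\{h^*<r\}$, which is connected, and let $U'$ be the component of $\{h^*>r'\}$ containing $O'$. Suppose that the boundary sphere $\sigma$ of a wall separates $U$ from $U'$. Then $\min_\sigma h^*\geqslant r$. Also $\min_\sigma h^*\leqslant r'$, for otherwise $h^*>r'$ on the whole closed cap containing $O'$, and $U'$ would meet $\sigma$. Only finitely many walls separate the interiors of $O$ and $O'$. We can therefore choose $r,r'$ so that no wall separates $U$ from $U'$. Put $Y=\overline U$ and $Y'=\overline{U'}$.

For $w\in W$, count the walls whose open cap on the side away from $wo$ contains $Y$ or $Y'$. This number is finite. If it is positive, one of these walls bounds $wP$, and crossing it lowers the number. So it vanishes for some $w$. Translate by $w^{-1}$, and truncate and rescale $h^*$.
\end{proof}

\section{Quasi-isometries of buildings}\label{qi}

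\paragraph{Energy and persistence}
For a function $u$ on $\Delta$ let $\nabla u(x)$ be the maximum of $|u(y)-u(x)|$ over the neighbours $y$ of $x$, and put $u_\omega=u\circ\iota_\omega$. There are $q_w$ chambers over $w$, so
\begin{equation}\label{random}
\|\nabla u\|_p^p\asymp\E\,[u_\omega]_p^p .
\end{equation}
Let $A_p$ be the space of functions on $Z$ having a continuous extension to $\Delta\cup Z$ with $\|\nabla u\|_p<\infty$. Let $\|u\|_{A_p}$ be the infimum of $\|\nabla u\|_p$ over such extensions. Every quasi-isometry $F$ of $\Delta$ preserves $A_p$, with a bound on the norm which a priori depends on $F$.

For $u\in A_p$ and non-zero $\alpha\in H$ define
\[
u^+(\alpha)=\inf_z\max_{\partial z}u,\qquad u^-(\alpha)=\sup_z\min_{\partial z}u,\qquad
\pi_u(\alpha)=\max\{0,\,u^+(\alpha)-u^-(\alpha)\},
\]
where $z$ ranges over the cycles detecting $\alpha$. Let $D_u(r)$ be the rank of the subgroup generated by the classes with $\pi_u(\alpha)>r$, and put
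\[
\cP(u)=\int_0^\infty D_u(r)\,p\,r^{p-1}\,dr .
\]
These definitions involve only classes, cycles and limit sets. Consequently
\begin{equation}\label{exact}
\cP(u\circ F)=\cP(u)\quad\text{for every quasi-isometry $F$ of $\Delta$.}
\end{equation}

\begin{teo}\label{equiv}
There is $p>Q$ such that $\cP(u)\asymp\|u\|_{A_p}^p$ for all $u\in A_p$. Hence $\|u\circ F\|_{A_p}\lesssim\|u\|_{A_p}$, with a constant independent of the quasi-isometry $F$.
\end{teo}

The proof occupies the next four paragraphs. Let $Q<p\leqslant Q+1$ and $u\in A_p$. Fix a continuous extension with $\|\nabla u\|_p\leqslant2\|u\|_{A_p}$; if $\|u\|_{A_p}=0$, then $u$ is constant by~\eqref{random} and Lemma~\ref{hardy}, and there is nothing to prove.

\paragraph{The upper bound}
Fix $b$ as in Section~\ref{buildings}. For regular $x$ let $T_i(x)$ be the set of chambers of length $|x|+i$ which lie in the support of some $z_{x,\omega}$. Each chamber in the support of $z_{x,\omega}$ is reached from $x$, inside that support, by at most $n$ steps at constant length followed by steps increasing the length. So the oscillation of $u$ on $\partial z_{x,\omega}$ is at most a constant times the sum over $i$ of the maximum of $\nabla u$ on the part of the support in $T_i(x)$.

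Each chamber of $T_i(x)$ lies in the support with probability at most $2^{-i}$. We can therefore choose a cycle $z_x=z_{x,\omega}$ on whose limit set $u$ has oscillation
\[
\theta(x)\lesssim\sum_{i\geqslant0}\Big(2^{-i}\sum_{y\in T_i(x)}\nabla u(y)^p\Big)^{1/p}.
\]
By Dilworth's theorem every $N(w)$ is a union of $n$ chains, so a given $y$ lies in $T_i(x)$ for $\lesssim(i+1)^n$ chambers $x$. Minkowski's inequality gives $\sum_x\theta(x)^p\lesssim\|\nabla u\|_p^p$.

If $\pi_u(\alpha)>r$, then $\alpha$ is annihilated by every $z_x$ with $\theta(x)\leqslant r$. By Lemma~\ref{basis}, a class annihilated by these cycles is determined by its coefficients on the remaining regular chambers. Thus $D_u(r)\leqslant\#\{x:\theta(x)>r\}$, and $\cP(u)\lesssim\|u\|_{A_p}^p$.

\paragraph{Depth and descents}
The \emph{depth} of a wall $t$ is the largest $j$ for which there is a chain $t_1<\dots<t_j=t$. There are finitely many walls of each depth. The depth of $w$, or of a chamber $(w,a)$, is the largest depth of a wall in $N(w)$. If it is $j\geqslant1$, the walls of depth $j$ in $N(w)$ meet pairwise; we call them the \emph{last walls} of $w$. Deleting them gives the \emph{parent} of $w$, or of $(w,a)$, which has depth $j-1$.

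A \emph{descent} is an infinite sequence of successive children. It lies along a geodesic gallery, so it has a limit at infinity. If $\xi$ is the limit of a descent from an element $w$ of depth $j$, every wall $t$ of depth at most $j$ with $\xi\in C_t$ belongs to $N(w)$.

For a wall $t$ let $g_t\in W$ be defined by $N(g_t)=\{t':t'<t\}$.

\begin{lemma}\label{gate}
If $t$ is a last wall of $w$, then $N(w)\setminus N(g_t)$ has at most $2n$ elements.
\end{lemma}
\begin{proof}
Let $t$ have depth $j$. The case $j=1$ is clear, so take $t^-<t$ of depth $j-1$. Every $t'\in N(w)\setminus N(g_t)$ meets $t$. If $t'$ also meets $t^-$, it contains the common perpendicular of $t^-$ and $t$, and there are at most $n$ such walls. Otherwise $t^-<t'$, so $t'$ is one of the at most $n$ last walls.
\end{proof}

Suppose that $w$ has a last wall of type $s_0$, and that $s_{i+1}$ does not commute with $s_i$ for $i\geqslant0$. Then $w,ws_1,ws_1s_2,\dots$ is a descent. For $w=1$ the generator $s_1$ is arbitrary. In a compact right-angled polytope of dimension at least two, each facet is disjoint from at least two others. So there are at least two choices at every step. Applied to a facet $s$ of $P$, the same fact shows that if $s_0\neq s$ commutes with $s$, there are at least two choices at every step among the generators other than $s$ that commute with $s$. Choosing uniformly gives, in either case, a random descent whose $i$-th term takes each value with probability at most $2^{-i}$.

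\paragraph{The martingale}
List the walls in order of non-decreasing depth and reveal their colours one at a time. This gives a martingale of conditional expectations of $u_\omega$, with values in the continuous functions on $W\cup\Sp$. Let $d_t$ be its increment at the wall $t$. Let $u^j$ be the conditional expectation given the colours of all walls of depth at most $j$. By continuity $u^j\to u_\omega$ uniformly.

For $p\geqslant2$, the increments of a scalar martingale with limit $X$ satisfy $\sum_t\E|d_t|^p\leqslant2^p\E|X|^p$, by interpolation between $p=2$ and $p=\infty$. Apply this to each difference $X=u_\omega(ws)-u_\omega(w)$. With~\eqref{random} we get
\begin{equation}\label{cotype}
\sum_t\E\,[d_t]_p^p\lesssim\|u\|_{A_p}^p .
\end{equation}

The function $d_t$ vanishes at $w$ unless $t\in N(w)$, and vanishes on $\Sp\setminus C_t$. So every non-zero term of $[d_t]_p^p$ involves elements $w$ with $N(w)\supset N(g_t)$. For these, $q_w=q_{g_t}q_{g_t^{-1}w}$. Applying Corollary~\ref{eta} to the translate $d_t\circ g_t$ gives
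\begin{equation}\label{gain}
q_{g_t}\sup_\Sp|d_t|^p\leqslant\eta(p)\,[d_t]_p^p .
\end{equation}

Let $y=(w,a)$ have depth $j\geqslant1$ and let $\xi$ be the limit of a descent from $w$. Then $u^j(\xi)$ and $u^{j-1}(\xi)$ take the same values for all $\omega$ extending $a$. Let $\delta(y)$ be the supremum of $|u^j(\xi)-u^{j-1}(\xi)|$ over such $\xi$, and put $\delta(c_0)=0$. Only the last walls of $w$ contribute to this difference, so for every $\omega$,
\[
\delta(\iota_\omega w)\leqslant\sum_{t\text{ last wall of }w}\ \sup_\Sp|d_t| .
\]
By Lemma~\ref{gate}, each $t$ is a last wall of boundedly many $w$, and these have $q_w\lesssim q_{g_t}$. Combining this with~\eqref{cotype} and~\eqref{gain}, we obtain
\begin{equation}\label{delta}
\sum_y\delta(y)^p=\sum_wq_w\,\E\,\delta(\iota_\omega w)^p\lesssim\eta(p)\,\|u\|_{A_p}^p .
\end{equation}

\paragraph{The lower bound}
Write $\pi(x)=\pi_u(v_x)$. The chambers are covered by $2^{\#S}$ bases of $H$, so at most $2^{\#S}D_u(r)$ of them have $\pi(x)>r$. Hence $\|\pi\|_p^p\lesssim\cP(u)$. Put
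\[
M(x)=\sum_{i\geqslant1}\Big(2^{1-i}\sum_y\delta(y)^p\Big)^{1/p},
\]
where the inner sum runs over the descendants of $x$ after $i$ generations. Each chamber has at most one ancestor $i$ generations back, so $\|M\|_p\lesssim\|\delta\|_p$.

Let $x=(w,a)$ have depth $j$. Consider a random descent from $w$ whose $i$-th term takes each value with probability at most $2^{1-i}$, and let $\xi$ be its limit. Call the mean of $u^j(\xi)$, computed with the colours $a$, an \emph{average at $x$}.

\begin{lemma}\label{average}
Any two averages at $x$ differ by at most $\pi(x)+2M(x)$.
\end{lemma}
\begin{proof}
Let $z$ detect $v_x$. By~\eqref{lift} the descent lifts to a descent $x,x_1,x_2,\dots$ in the support of $z$. Choose $\omega$ extending all its colours. Then $\iota_\omega(\xi)\in\partial z$, and
\[
|u(\iota_\omega\xi)-u^j(\xi)|\leqslant\sum_{i\geqslant1}\delta(x_i).
\]
By H\"older's inequality the mean of the right-hand side is at most $M(x)$. So the average lies between $\min_{\partial z}u-M(x)$ and $\max_{\partial z}u+M(x)$. As $z$ is arbitrary, it lies between $u^-(v_x)-M(x)$ and $u^+(v_x)+M(x)$.
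\end{proof}

Let $\bar u(x)$ be the average at $x$ given by one of the random descents constructed after Lemma~\ref{gate}. It is a mean of values of $u$ at endpoints of geodesic rays from $c_0$ through $x$. So $\bar u$ is a continuous extension of $u|_Z$.

Let $x=(w,a)$ have depth $j$, and let $x'=(ws,a')$ extend it. There are two cases.
\begin{itemize}
\item If $x'$ has depth $j+1$, it is a child of $x$. The descent defining $\bar u(x')$, preceded by $w$, gives an average at $x$ within $\delta(x')$ of $\bar u(x')$.
\item If $x'$ has depth $j$, the type $s_0$ of any last wall of $w$ differs from $s$ and commutes with $s$. Choose $s_1,s_2,\dots$ at random among the generators commuting with $s$, as above. The descents $ws_1\cdots s_i$ and $wss_1\cdots s_i$ remain adjacent, so they have the same limit. They give an average at $x$ and an average at $x'$ which are equal.
\end{itemize}
In both cases Lemma~\ref{average} gives
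\[
|\bar u(x)-\bar u(x')|\leqslant\pi(x)+\pi(x')+2M(x)+2M(x')+\delta(x').
\]
Two adjacent chambers of equal length are extensions of a common chamber. Therefore, by~\eqref{delta},
\[
\|u\|_{A_p}^p\leqslant\|\nabla\bar u\|_p^p\lesssim\|\pi\|_p^p+\|\delta\|_p^p\lesssim\cP(u)+\eta(p)\|u\|_{A_p}^p .
\]
The implied constants do not depend on $p\in(Q,Q+1]$. By Corollary~\ref{eta} the last term can be absorbed when $p$ is close to $Q$. Together with the upper bound and~\eqref{exact}, this proves Theorem~\ref{equiv}.\hfill$\square$

\paragraph{Images of chambers have bounded size}
From now on $p$ is as in Theorem~\ref{equiv}. Let $d_c$ be a visual metric on $Z$ based at the chamber $c$, with a fixed parameter $\kappa>1$.

\begin{lemma}\label{annuli}
For every $C$ there is $\varepsilon>0$ with the following property. Let $K,K'\subset Z$ be non-degenerate continua, and suppose that some $u$ with $\|u\|_{A_p}\leqslant C$ equals $0$ on $K$ and $1$ on $K'$. Then $d_c(K,K')\geqslant\varepsilon$ for some chamber $c$.
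\end{lemma}
\begin{proof}
Work first with $d=d_{c_0}$. Let $\rho$ be the smaller of the two diameters, and let $\zeta\in K$ be a point closest to $K'$. Extend $u$ with $\|\nabla u\|_p\leqslant2C$, and let $\gamma_k$ be the $\ell^p$-norm of $\nabla u$ on the chambers of length $k$.

Suppose that $d(K,K')<\kappa^{-i-1}$ and $\kappa^{-i}<\rho/3$. For each $r\in[\kappa^{-i-1},\kappa^{-i}]$ both continua contain a point at distance $r$ from $\zeta$. Choose $r$ uniformly, and take geodesic rays from $c_0$ to these two points. At time $i$ the rays are a bounded distance apart. At time $i+j$ each of them passes through a given chamber with probability $\lesssim\kappa^{-j}$. Summing the increments of $u$ along the rays gives
\[
1\lesssim\sum_{j\geqslant-C'}\kappa^{-j/p}\gamma_{i+j},
\]
where $C'$ depends only on $\Delta$. By Minkowski's inequality the number of such $i$ is $\lesssim C^p$. Hence $d(K,K')\geqslant\varepsilon'\rho$, with $\varepsilon'>0$ depending only on $C$.

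Say $\diam K=\rho$. Let $c$ lie on a ray from $c_0$ to $\zeta$, at distance $\log_\kappa(1/\rho)$ up to a bounded error. For $\xi\in K$ and $\xi'\in K'$ the change of base point gives
\[
d_c(\xi,\xi')\asymp\frac{d(\xi,\xi')}{\max\{\rho,d(\zeta,\xi')\}}\gtrsim\min\{1,\varepsilon'\}.\qedhere
\]
\end{proof}

\begin{prop}\label{bounded}
There is $R$ such that, for every quasi-isometry $F$ of $\Delta$ and every chamber $x$, the class $Fv_x$ is supported in a ball of radius $R$.
\end{prop}
\begin{proof}
Since $\Gamma$ is transitive on chambers, we may take $x=c_0$. Let $f,Y,Y'$ be given by Lemma~\ref{two}, and put
\[
K=\bigcup_\omega\iota_\omega(Y),\qquad K'=\bigcup_\omega\iota_\omega(Y').
\]
If $\omega$ and $\omega'$ differ only at the wall $t$, then $\iota_\omega(Y)$ meets $\iota_{\omega'}(Y)$, because $Y\not\subset C_t$. The colourings differing from a given one at finitely many walls are dense in $\Omega$. So $K$ is a continuum, and so is $K'$.

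Extend $f$ to $W$ by Lemma~\ref{hardy}. The function $u(w,a)=f(w)$ defines an element of $A_p$ equal to $0$ on $K$ and to $1$ on $K'$. By~\eqref{lift}, the limit set of every cycle detecting $v_{c_0}$ meets both $K$ and $K'$.

Apply $F$. By Theorem~\ref{equiv} and Lemma~\ref{annuli} there is a chamber $c$ with $d_c(FK,FK')\geqslant\varepsilon$, where $\varepsilon$ does not depend on $F$. Every cycle detecting $Fv_{c_0}$ thus has a limit set of $d_c$-diameter at least $\varepsilon$. Now use $c$ as base chamber, and let $y$ be a longest chamber in the expansion of $Fv_{c_0}$. The cycle $z_{y,\omega}$ detects this class, and its limit set has diameter $\lesssim\kappa^{-|y|}$. This bounds $|y|$.
\end{proof}

\section{Main results}\label{results}

Let $L$ be the group of quasi-isometries of $\Delta$ modulo bounded distance.

\paragraph{The quasi-isometry group is locally compact}
For $F\in L$ let $\widetilde F(x)$ be the centre of a ball of radius $R$ supporting $Fv_x$. By Lemma~\ref{far}, $\widetilde F$ lies at bounded distance from any representative of $F$.

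As $x$ runs over a panel, the classes $Fv_x$ have sum zero, and no proper non-empty subsum vanishes. If the points $\widetilde F(x)$ formed a set of very large diameter, some of them would lie in a ball, and the others outside a concentric ball of much larger radius. This would contradict Lemma~\ref{far}. So $\widetilde F$ is Lipschitz with a constant independent of $F$. It follows that $v_x=F^{-1}Fv_x$ is supported in a ball of uniform radius around $\widetilde{F^{-1}}(\widetilde F(x))$. By Lemma~\ref{far} this point is uniformly close to $x$.

Thus all elements of $L$ are represented by quasi-isometries with the same constants. By a standard Arzel\`a--Ascoli argument (see~\cite{Fur}), $L$ is locally compact in the topology of uniform convergence on $Z$, and contains $\Gamma$ as a cocompact lattice. An element close to the identity moves the chambers of a large ball by a uniformly bounded amount. The resulting bounded homotopy shows that it fixes the classes supported near the centre. So every $\alpha\in H$ has an open stabilizer in $L$.

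\paragraph{The form is invariant}
Let $\mu$ be the $L$-invariant probability measure on the compact space $L/\Gamma$. The form
\[
(\alpha,\beta)\longmapsto\int_{L/\Gamma}(F^{-1}\alpha,F^{-1}\beta)\,d\mu(F\Gamma)
\]
is non-zero and $L$-invariant. By Lemma~\ref{unique} it is a multiple of $(\cdot,\cdot)$. Hence $L$ preserves $(\cdot,\cdot)$.

\paragraph{Quasi-isometric rigidity}
We prove Theorem~\ref{main}. Let $F\colon\Delta\to\Delta'$ be a $k$-quasi-isometry. The two buildings have the same dimension, since this is the top degree of their compactly supported cohomology. The map $F$ conjugates $L$ to the quasi-isometry group of $\Delta'$, so it pulls the form of $\Delta'$ back to an $L$-invariant form on $H$. By Lemma~\ref{unique} this is a multiple of the form of $\Delta$. Both forms have minimum $1$ on non-zero integral classes, so they are equal. Proposition~\ref{short} now gives a bijection $\sigma$ between the sets of chambers with
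\[
Fv_x=\pm v_{\sigma(x)} .
\]

The function $-\log|(v_x,v_y)|$ is the path metric on the graph of chambers in which edges of type $s$ have length $\log q_s$. Two distinct chambers are adjacent exactly when no third chamber lies between them for this metric. So $\sigma$ is an isomorphism of graphs. It preserves panels, which are the maximal complete subgraphs.

Two facets of a chamber meet if and only if edges from the two panels are consecutive sides of an embedded $4$-cycle. Thus at each chamber $\sigma$ induces a combinatorial isomorphism $P\to P'$ carrying $q$ to $q'$. At two chambers sharing a facet, these isomorphisms agree on that facet and on all facets meeting it, so they coincide. The resulting isomorphism is realized by an isometry $P\to P'$, by Mostow rigidity applied to the reflection groups. Hence $\sigma$ is induced by an isometry $\Delta\to\Delta'$.

The class $v_{\sigma(x)}$ is supported in a ball around $F(x)$ whose radius is bounded in terms of $k$. By Lemma~\ref{far}, the distance from $\sigma$ to $F$ is bounded in terms of $k$. Finally, isometries permute the chambers, because every facet is singular. An isometry at bounded distance from the identity acts trivially on $H$, so it fixes every chamber and is the identity. This gives uniqueness.\hfill$\square$

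\paragraph{Quasi-isometry implies commensurability}
The isometry $P\to P'$ found above proves Corollary~\ref{class}.

For Corollary~\ref{comm}, conjugate the left translations of $G$ by a quasi-isometry $G\to\Delta$. This gives quasi-isometries of $\Delta$ with uniform constants. By Theorem~\ref{main} each is uniformly close to a unique isometry. We obtain an isometric action of $G$ whose orbit map is a quasi-isometry, so the action is proper and cocompact.

The hyperbolic group $G$ then acts in the same way on the CAT$(0)$ cube complex associated with the building. By Agol's theorem~\cite{Ago} it has a finite-index subgroup $G'$ acting freely with special quotient. The quasiconvex subgroups of $G'$ are separable~\cite{HW}. Shepherd~\cite{She}, extending Haglund~\cite{Hag}, proved that a uniform lattice in the automorphism group of this cube complex whose convex subgroups are separable is commensurable with a conjugate of $\Gamma$. This applies to $G'$.\hfill$\square$

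\section{Counterexamples}\label{counter}

\paragraph{Thin facets}
If all $q_s$ are allowed to equal $1$, then $\Delta=\HH^n$, and Theorem~\ref{main} fails. A single facet $s$ with $q_s=1$ already invalidates Corollary~\ref{class}. Indeed, doubling $P$ along $s$ gives a different right-angled polytope, whose graph product has index two in $\Gamma(P,q)$.

\paragraph{Chambers which are not polytopes}
Fix $s\in S$, and let $\Gamma'$ be the kernel of the homomorphism $\Gamma\to\mathbb Z/(q_s+1)$ killing the other generators. It is again a graph product of cyclic groups of order at least three. Its generators are the neighbours of $s$, together with $q_s+1$ conjugates of each generator not commuting with $s$. Its building is thick, Gromov hyperbolic and quasi-isometric to $\Delta$. But its chambers have more neighbours than those of $\Delta$, so the two buildings are not isomorphic. Thus a quasi-isometry between arbitrary thick Gromov hyperbolic right-angled buildings need not be close to an isomorphism.

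\end{document}
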